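\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,cite}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\usepackage[left=2.8cm,right=2.8cm,top=2.9cm,bottom=2.9cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}^{N-1}}

\title[A short proof of uniqueness in the ball]{A short proof of uniqueness and nondegeneracy for the fractional Lane-Emden equation in the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of DelaTorre and Parini that the subcritical fractional Lane-Emden equation in a ball of $\R^N$, $N\ge2$, has a unique least-energy solution up to sign, and that this solution is non-degenerate. Both assertions follow from a Hopf Lemma for radial solutions of linear equations with a monotone potential, which holds regardless of the number of sign changes. We derive it from the Green function of the ball by one-variable calculus. The proof requires no extension problem, no counting of nodal domains and no continuation in the exponent.
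\end{abstract}

\maketitle

\section{Introduction}

Let $B\subset\R^N$ be a ball, $s\in(0,1)$ and $1<p<\frac{N+2s}{N-2s}$. We consider the \emph{fractional Lane-Emden equation}
\begin{equation}\label{eq:main}
\left\{\begin{array}{r c l l}
(-\Delta)^s u &=& u^p & \text{in }B,\\ u&=&0 & \text{in }\R^N\setminus B,
\end{array}\right.
\end{equation}
where $u^p$ stands for $|u|^{p-1}u$. For $s=1$, Gidas, Ni and Nirenberg \cite{GNN} showed that positive solutions are radial, and uniqueness then follows from scaling and from uniqueness for the radial Cauchy problem.

For $s<1$ radial symmetry persists, but there is no Cauchy problem to appeal to. Uniqueness of positive solutions was obtained by Dieb, Ianni and Salda\~na \cite{DIS} when $p$ or $s$ is near $1$, by Fall and Weth \cite{FW1} when $N=1$, and by De Marchis, Ianni and Salda\~na \cite{DMIS} when $p$ is nearly critical. More is known about \emph{least-energy solutions}, that is, solutions of \eqref{eq:main} which minimize
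\begin{equation}\label{eq:quotient}
\mathcal R(\varphi):=\|\varphi\|_{L^{p+1}(B)}^{-2}\int_{\R^N}\int_{\R^N}\frac{|\varphi(x)-\varphi(y)|^2}{|x-y|^{N+2s}}\,dx\,dy
\end{equation}
on $H^s_0(B)\setminus\{0\}$. The following result is due to DelaTorre and Parini \cite{DP} and, independently and for a more general equation, to Fall and Weth \cite{FW2}. Our purpose is to give a simpler proof of it.

\begin{thm}\label{thm:main}
Let $N\ge2$, $s\in(0,1)$ and $p\in\left(1,\frac{N+2s}{N-2s}\right)$. Up to multiplication by $-1$, problem \eqref{eq:main} has exactly one least-energy solution $u\in H^s_0(B)$. It has a strict sign in $B$, it is radially symmetric and non-degenerate, and its Morse index is one.
\end{thm}

The proofs in \cite{DP,FW2} follow the scheme introduced by Lin \cite{Lin} in the local case. By minimality, a nontrivial solution of the linearized equation is a second eigenfunction. If it is radial, its Caffarelli-Silvestre extension has two nodal domains. A topological argument then limits its sign changes, and this leads to a Hopf Lemma which contradicts the fractional Pohozaev identity of \cite{RS2}. Nonradial solutions are excluded separately. Finally, uniqueness is deduced from nondegeneracy by continuing the solutions in $p$ to the range covered by \cite{DIS}.

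We show that the Hopf Lemma needs no information on sign changes. If $V$ is continuous, positive, radial and nonincreasing, then \emph{every} nontrivial radial Dirichlet solution of $(-\Delta)^sw=Vw$ in $B$ has nonzero fractional normal derivative (Proposition \ref{prop:hopf}). The proof consists in evaluating one integral in two ways, which give opposite signs. Since no spectral assumption is made, the result also applies to the difference of two positive solutions of \eqref{eq:main}. Two such solutions with the same energy have the same normal derivative, so they coincide, and the continuation argument is no longer needed.

Apart from the standard existence, regularity and symmetry of positive solutions, we only use the formula for the Green function of the ball. The Pohozaev identities we need follow from it in a few lines. The argument in fact gives nondegeneracy of all positive solutions. As a by-product we obtain their uniqueness (Corollary \ref{cor:all}), which was left open in \cite{DP} and, to our knowledge, has remained so; see the account in \cite{DMIS}.

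Proposition \ref{prop:hopf} is a boundary counterpart of a theorem of Frank, Lenzmann and Silvestre \cite{FLS}. They proved, by a monotonicity formula for the extension, that nontrivial decaying radial solutions in $\R^N$ cannot vanish at the origin when the potential is monotone. The idea of exploiting the monotonicity of $V$ through an energy identity comes from there. A different continuation-free approach to uniqueness, for equations on the real line, was recently developed by Jiang, Zeng and Zhou \cite{JZZ}.

Section \ref{sec:prelim} collects the known facts we use and writes the Green operator in the variable $|x|^2$. In Section \ref{sec:lin} we show that solutions of the linearized equation are radial and have zero normal derivative. Section \ref{sec:hopf} is devoted to the Hopf Lemma, and Section \ref{sec:uniq} to Theorem \ref{thm:main}. General positive solutions and some open questions are discussed in Section \ref{sec:final}.

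\section{Notations and preliminary results}\label{sec:prelim}

\subsection{Functional setting}
From now on $N\ge2$ and, after a translation and a scaling, $B$ is the unit ball. The space $H^s_0(B)$ consists of the functions in $H^s(\R^N)$ which vanish outside $B$, with the scalar product
\[
\langle w,\varphi\rangle:=\int_{\R^N}\int_{\R^N}\frac{(w(x)-w(y))(\varphi(x)-\varphi(y))}{|x-y|^{N+2s}}\,dx\,dy .
\]
We say that $w\in H^s_0(B)$ solves $(-\Delta)^sw=f$ in $B$ if $\langle w,\varphi\rangle=\int_Bf\varphi$ for all $\varphi\in H^s_0(B)$. Any other normalization of $(-\Delta)^s$ merely multiplies the solutions of \eqref{eq:main} by a constant. The fractional normal derivative of a radial function is
\[
\partial^s_nw:=\lim_{|x|\to1^-}\frac{w(x)}{(1-|x|)^s}.
\]

For $f\in L^{2N/(N+2s)}(B)$, the solution of $(-\Delta)^sw=f$ in $H^s_0(B)$ is $Gf(x):=\int_BG(x,y)f(y)\,dy$, where
\begin{equation}\label{eq:green}
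G(x,y)=\kappa\,|x-y|^{2s-N}\int_0^{\frac{(1-|x|^2)(1-|y|^2)}{|x-y|^2}}\frac{z^{s-1}}{(1+z)^{N/2}}\,dz,\qquad\kappa=\kappa(N,s)>0 .
\end{equation}
This classical formula goes back to M. Riesz. See \cite[Theorems 3.1 and 3.2]{Bucur} for smooth $f$; the general case follows by density.

\subsection{Least-energy solutions}\label{sec:least}
Since $H^s_0(B)$ is compactly embedded in $L^{p+1}(B)$, the quotient \eqref{eq:quotient} attains its infimum $S>0$, and a suitable multiple of a minimizer solves \eqref{eq:main}. Testing \eqref{eq:main} with $u$ shows that every least-energy solution satisfies
\begin{equation}\label{eq:level}
\langle u,u\rangle=\int_B|u|^{p+1}=S^{\frac{p+1}{p-1}} .
\end{equation}
A minimizer cannot change sign, as otherwise $\mathcal R(|u|)<\mathcal R(u)$. We may thus assume $u\ge0$, and then $u=G(u^p)>0$ in $B$.

We use two standard facts.
\begin{itemize}
\item Every positive solution $u\in H^s_0(B)$ of \eqref{eq:main} belongs to $C^s(\R^N)\cap C^\infty(B)$, and it is radial and radially decreasing. This follows from regularity theory \cite{RS1} and the moving plane method \cite[Corollary 1.2]{JW}; see \cite[Lemma 2.1]{FW1}.
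\item For such $u$, every solution $w\in H^s_0(B)$ of $(-\Delta)^sw=pu^{p-1}w$ in $B$ belongs to $C^s(\R^N)$; see \cite[Section 2.2]{DIS}.
\end{itemize}

\subsection{The Green operator in the variable $t=|x|^2$}
We regard radial functions as functions of $t=|x|^2\in[0,1]$, without changing their names. Set
\[
\beta:=\frac N2-1\ge0,\qquad h(t):=(1-t)^{s-1},\qquad (f,g):=\int_0^1f(t)g(t)\,t^\beta\,dt .
\]
Thus $(f,g)$ is a fixed multiple of $\int_Bfg$. With $c:=\kappa|\Sp|/2$ and $\ell=0,1,2,\dots$, define
\begin{equation}\label{eq:K}
K_\ell f(t):=c\int_t^1(\tau-t)^{s-1}\tau^{-s-\beta}\int_0^\tau(\tau-\sigma)^{s-1}\Big(\frac{\sqrt{t\sigma}}{\tau}\Big)^{\ell}f(\sigma)\,\sigma^\beta\,d\sigma\,d\tau .
\end{equation}
With respect to $(\cdot,\cdot)$, these operators have positive symmetric kernels, which decrease with $\ell$.

The next lemma is a version for the ball of the classical factorization of radial Riesz potentials into two Abel integrals \cite{Rubin}. It can also be read as an integrated Hadamard formula, cf.\ \cite{DS}.

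\begin{lem}\label{lem:green}
Let $f\in L^\infty(B)$, let $H$ be a spherical harmonic of degree $\ell$, and write $f_H(t):=\int_{\Sp}f(\sqrt t\,\xi)H(\xi)\,d\xi$. Then $(Gf)_H=K_\ell f_H$. In particular, $Gf=K_0f$ if $f$ is radial.
\end{lem}

\begin{proof}
Let $x=\sqrt t\,\xi$ and $y=\sqrt\sigma\,\eta$ with $\xi,\eta\in\Sp$. In \eqref{eq:green} substitute
\[
z=\frac{(\tau-t)(\tau-\sigma)}{\tau|x-y|^2},\qquad\max\{t,\sigma\}<\tau<1 .
\]
With $\rho:=\sqrt{t\sigma}/\tau$ we have $dz=(1-\rho^2)|x-y|^{-2}d\tau$ and $1+z=\tau|\xi-\rho\eta|^2|x-y|^{-2}$. Hence
\[
G(x,y)=\kappa\int_{\max\{t,\sigma\}}^1(\tau-t)^{s-1}(\tau-\sigma)^{s-1}\tau^{-s-\beta}\,\frac{1-\rho^2}{|\xi-\rho\eta|^N}\,d\tau .
\]
The last factor is the classical Poisson kernel, so its integral against $H(\xi)\,d\xi$ is $|\Sp|\rho^\ell H(\eta)$. Since $dy=\frac12\sigma^\beta d\sigma\,d\eta$, the claim follows.
\end{proof}

For $f\in L^\infty(0,1)$, we denote the inner integral in $K_0f$ by
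\begin{equation}\label{eq:A}
Af(\tau):=\int_0^\tau(\tau-\sigma)^{s-1}f(\sigma)\,\sigma^\beta d\sigma=\tau^{s+\beta}\int_0^1(1-\theta)^{s-1}\theta^\beta f(\theta\tau)\,d\theta .
\end{equation}
Bounding $|f|$ by $\|f\|_\infty$ in these two expressions gives, respectively,
\begin{equation}\label{eq:bounds}
|Af(\tau)-Af(1)|\le\frac2s\|f\|_\infty(1-\tau)^s,\qquad|K_0f(t)|\le\frac c{s^2}\|f\|_\infty(1-t)^s .
\end{equation}
In particular, by Fubini's theorem, $(K_\ell f,g)=(f,K_\ell g)$ whenever $f$ is bounded and $g$ is integrable. Moreover, since $Af(1)=(h,f)$,
\begin{equation}\label{eq:normal}
\partial^s_n(K_0f)=\frac{2^sc}{s}\,(h,f).
\end{equation}

\section{The linearized problem}\label{sec:lin}

In this section $u$ is a positive solution of \eqref{eq:main} and $V:=pu^{p-1}$. The \emph{Morse index} of $u$ is the number of negative Dirichlet eigenvalues of $(-\Delta)^s-V$ in $B$, counted with multiplicity. We call $u$ \emph{non-degenerate} if the problem
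\begin{equation}\label{eq:lin}
(-\Delta)^sw=Vw\quad\text{in }B,\qquad w\in H^s_0(B),
\end{equation}
has only the trivial solution. The index is computed in the usual way, as in \cite{Lin,DP}.

\begin{prop}\label{prop:morse}
If $u$ is a least-energy solution, then its Morse index is one.
\end{prop}

\begin{proof}
Let $Q(\varphi):=\langle\varphi,\varphi\rangle-\int_BV\varphi^2$. Then $Q(u)=(1-p)\langle u,u\rangle<0$. If $\langle u,\varphi\rangle=\int_Bu^p\varphi=0$, Taylor's formula gives
\[
\mathcal R(u+\varepsilon\varphi)=S\Big(1+\varepsilon^2\frac{Q(\varphi)}{\langle u,u\rangle}+o(\varepsilon^2)\Big).
\]
Hence $Q\ge0$ on a subspace of codimension one.
\end{proof}

Minimality plays no role in the rest of the section. Let $\zeta:=-du/dt$, which is nonnegative and integrable on $(0,1)$. The following identities express the effect of translations and dilations on $u$.

\begin{lem}\label{lem:derivative}
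Let $b:=c\,(h,u^p)>0$. Then, almost everywhere in $(0,1)$,
\begin{align}
\sqrt t\,\zeta&=K_1(V\sqrt t\,\zeta)+b\sqrt t\,h,\label{eq:translation}\\
t\zeta+su&=K_0(Vt\zeta)+b\,h.\label{eq:dilation}
\end{align}
\end{lem}

\begin{proof}
Since $(u^p)'=-V\zeta$, the second expression in \eqref{eq:A} gives
\[
\tau^{-s-\beta}A(u^p)(\tau)=(h,u^p)+\int_\tau^1\gamma,\qquad\text{where }\ \gamma(\tau):=\int_0^1(1-\theta)^{s-1}\theta^{\beta+1}(V\zeta)(\theta\tau)\,d\theta .
\]
We insert this in $u=K_0(u^p)$. All integrands being nonnegative, Tonelli's theorem yields
\[
su(t)=b(1-t)^s+c\int_t^1(\tau-t)^s\gamma(\tau)\,d\tau,\qquad
\zeta(t)=b\,h(t)+c\int_t^1(\tau-t)^{s-1}\gamma(\tau)\,d\tau .
\]
Consequently
\[
t\zeta(t)+su(t)=b\,h(t)+c\int_t^1(\tau-t)^{s-1}\tau\gamma(\tau)\,d\tau .
\]
As $\gamma(\tau)=\tau^{-s-\beta-1}A(Vt\zeta)(\tau)$, the last two formulas give \eqref{eq:translation} and \eqref{eq:dilation}.
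\end{proof}

Both conclusions of the next proposition are known: see \cite{FW1,DIS2} for the first and \cite{DP,FW1} for the second. As in \cite{FW1}, the first comes from a comparison with the derivative of $u$.

\begin{prop}\label{prop:kernel}
Every solution $w$ of \eqref{eq:lin} is radial and satisfies $\partial^s_nw=0$.
\end{prop}

\begin{proof}
Let $H$ be a spherical harmonic of degree $\ell\ge1$. By Lemma \ref{lem:green} we have $w_H=K_\ell(Vw_H)$, so $\phi:=|w_H|$ satisfies $\phi\le K_1(V\phi)$. Pairing \eqref{eq:translation} with $V\phi$, we find
\[
b\,(\sqrt t\,h,V\phi)=\big(V\sqrt t\,\zeta,\ \phi-K_1(V\phi)\big)\le0 .
\]
Thus $w_H=0$ for all such $H$, which means that $w$ is radial, and $w=K_0(Vw)$. Now
\[
(u,Vw)=(K_0(u^p),Vw)=(u^p,w)=\tfrac1p(u,Vw),
\]
so $(u,Vw)=0$. When we pair \eqref{eq:dilation} with $Vw$, the terms containing $\zeta$ cancel and leave $b\,(h,Vw)=s\,(u,Vw)=0$. We conclude by \eqref{eq:normal}.
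\end{proof}

\section{Hopf's Lemma for radial solutions}\label{sec:hopf}

The local case suggests how to proceed. There the radial equation takes the form $m'=t^\beta Vw$ with $m=-t^{\beta+1}w'$. Writing $t^\beta wm$ once as $mm'/V$ and once as $-t^{2\beta+1}ww'$ shows that the Sonin-type energy $t^{2\beta+1}w^2+m^2/V$ is nondecreasing if $V$ is positive and nonincreasing. Hence $w$ and $m$ cannot both vanish at $t=1$ unless $w\equiv0$. For $s<1$ the first expression survives with suitable weights, and the following inequality replaces the second.

\begin{lem}\label{lem:positive}
Let $f\in L^\infty(0,1)$ satisfy $(h,f)=0$. Set $w:=K_0f$ and $m(t):=\int_0^th(r)f(r)\,r^\beta dr$. Then
\[
P:=\int_0^1\frac{w(t)\,m(t)}{(1-t)^{1+s}}\,t^\beta\,dt\ \ge\ 0,
\]
and the integral converges absolutely.
\end{lem}

\begin{proof}
\textbf{Step 1: $P$ as a quadratic form.} Let $Y(\tau):=(1-\tau)^{-1-s}Af(\tau)$. Since $Af(1)=0$, \eqref{eq:bounds} gives $|Y(\tau)|\le C/(1-\tau)$. We have
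\begin{align*}
w(t)&=c\int_t^1(\tau-t)^{s-1}\tau^{-s-\beta}(1-\tau)^{1+s}\,Y(\tau)\,d\tau,\\
m(t)&=\frac{\sin\pi s}{\pi}\,(1-t)^s\int_0^t(t-\sigma)^{-s}(1-\sigma)^s\,Y(\sigma)\,d\sigma .
\end{align*}
The first formula is the definition of $K_0$. The second is Abel's inversion: insert the definition of $Af$ and use
\[
\int_r^t\frac{(\sigma-r)^{s-1}(t-\sigma)^{-s}}{1-\sigma}\,d\sigma=\frac{\pi}{\sin\pi s}\,(1-r)^{s-1}(1-t)^{-s},
\]
which the substitution $z=\frac{(\sigma-r)(1-t)}{(t-\sigma)(1-r)}$ reduces to $\int_0^\infty\frac{z^{s-1}}{1+z}\,dz=\frac\pi{\sin\pi s}$.

We insert both formulas in $P$ and integrate first in $t\in(\sigma,\tau)$. With the abbreviations
\[
t=\sigma+\theta(\tau-\sigma),\qquad\omega=\theta^{-s}(1-\theta)^{s-1}\frac{(1-\sigma)^s}{1-t},
\]
the result is
\begin{equation}\label{eq:form}
P=\frac{c\sin\pi s}{\pi}\int_0^1\!\!\int_0^\tau k(\sigma,\tau)Y(\sigma)Y(\tau)\,d\sigma\,d\tau,\qquad
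k(\sigma,\tau):=\frac{(1-\tau)^{1+s}}{\tau^{s+\beta}}\int_0^1\omega\,t^\beta\,d\theta .
\end{equation}
Since $t\le\tau$, we have $0\le k\le C\tau^{-s}(1-\tau)^s$. The double integral therefore remains finite when $Y$ is replaced by $|Y|$. This justifies the use of Fubini's theorem and proves the absolute convergence of $P$.

\smallskip
\textbf{Step 2: $k(0,\tau)$ and $\partial_\sigma k(\sigma,\tau)$ are nonnegative and nonincreasing in $\tau$.} For the first function this is visible from
\[
k(0,\tau)=\Big(\frac{1-\tau}{\tau}\Big)^s\int_0^1\theta^{\beta-s}(1-\theta)^{s-1}\,\frac{1-\tau}{1-\theta\tau}\,d\theta .
\]
For the second, let $0<\sigma<\tau<1$ and regard $t$ and $\omega$ as functions of $(\theta,\sigma,\tau)$. Logarithmic differentiation shows that
\[
(1-\sigma)\,\partial_\sigma\omega=\Big(\frac{(1-\theta)(1-\sigma)}{1-t}-s\Big)\omega=\partial_\theta\big(\theta(1-\theta)\omega\big).
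\]
Since $\theta(1-\theta)\omega$ vanishes at $\theta=0$ and $\theta=1$, an integration by parts gives
\[
\partial_\sigma\int_0^1\omega\,t^\beta d\theta=\beta\int_0^1t^{\beta-1}(1-\theta)\,\omega\,\Big(1-\frac{\theta(\tau-\sigma)}{1-\sigma}\Big)d\theta .
\]
The last bracket equals $(1-t)/(1-\sigma)$, and so
\[
\partial_\sigma k(\sigma,\tau)=\beta\,(1-\sigma)^{s-1}\,\frac{(1-\tau)^{1+s}}{\tau^s}\int_0^1\Big(\frac{1-\theta}{\theta}\Big)^s\Big(\frac t\tau\Big)^\beta\,\frac{d\theta}{t}.
\]
Both $1/t$ and $t/\tau=\theta+(1-\theta)\sigma/\tau$ decrease with $\tau$, and $\beta\ge0$. This proves the claim.

\smallskip
\textbf{Step 3: conclusion.} Kernels with these properties are of positive type, by an argument familiar from Volterra equations (cf.\ \cite{Levin}). Let $Z_r(\tau):=\int_r^\tau Y$. Writing $k(\sigma,\tau)=k(0,\tau)+\int_0^\sigma\partial_\sigma k(r,\tau)\,dr$, where both terms are nonnegative, we turn the double integral in \eqref{eq:form} into
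\[
\int_0^1k(0,\tau)\,Z_0Z_0'\,d\tau+\int_0^1\Big(\int_r^1\partial_\sigma k(r,\tau)\,Z_rZ_r'\,d\tau\Big)dr .
\]
Each integral in $\tau$ has the form $\int_r^1aZ_rZ_r'$ with $a$ nonnegative and nonincreasing. It equals
\[
\int_0^\infty\Big(\int_{\{a>\lambda\}}Z_rZ_r'\,d\tau\Big)d\lambda .
\]
This is nonnegative, because $\{a>\lambda\}$ is an interval starting at $r$ and $Z_r(r)=0$.
\end{proof}

\begin{prop}\label{prop:hopf}
Let $V\in C(B)$ be positive, radial and radially nonincreasing. Let $w\in H^s_0(B)$ be a bounded radial solution of $(-\Delta)^sw=Vw$ in $B$. If $\partial^s_nw=0$, then $w\equiv0$.
\end{prop}

\begin{proof}
Let $f:=Vw$. Then $w=K_0f$, and $(h,f)=0$ by \eqref{eq:normal}. In the notation of Lemma \ref{lem:positive}, we have $m'=t^\beta hVw$ and $m(1)=0$. The function
\[
q(t):=\frac1{(1-t)^{2s}V(t)}
\]
is positive, continuous, strictly increasing and unbounded on $(0,1)$. Writing $\{q>\lambda\}=(t_\lambda,1)$, we obtain
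\[
0\le P=\int_0^1q\,mm'\,dt=\int_0^\infty\Big(\int_{t_\lambda}^1mm'\,dt\Big)d\lambda=-\frac12\int_0^\infty m(t_\lambda)^2\,d\lambda .
\]
The map $\lambda\mapsto t_\lambda$ is continuous and takes every value in $(0,1)$. Hence $m\equiv0$, and therefore $w\equiv0$.
\end{proof}

\section{Uniqueness of least-energy solutions}\label{sec:uniq}

It remains to apply Proposition \ref{prop:hopf} twice: to a solution of the linearized problem, and to the difference of two solutions.

\begin{prop}\label{prop:nondeg}
Every positive solution $u$ of \eqref{eq:main} is non-degenerate.
\end{prop}

\begin{proof}
By Proposition \ref{prop:kernel}, a solution $w$ of \eqref{eq:lin} is radial and $\partial^s_nw=0$. Proposition \ref{prop:hopf} with $V=pu^{p-1}$ gives $w\equiv0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
Existence, sign and symmetry were recalled in Section \ref{sec:least}. The Morse index and nondegeneracy are given by Propositions \ref{prop:morse} and \ref{prop:nondeg}. We prove uniqueness.

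Let $u$ be a positive solution, and pair \eqref{eq:dilation} with $u^p$. By the symmetry of $K_0$ and an integration by parts,
\[
(K_0(Vt\zeta),u^p)=(Vt\zeta,u)=p\,(t\zeta,u^p),\qquad(t\zeta,u^p)=\frac{N}{2(p+1)}\,(u,u^p).
\]
We thus recover the Pohozaev identity of \cite{RS2} in the form
\begin{equation}\label{eq:pohozaev}
c\,(h,u^p)^2=\Big(s-\frac{N(p-1)}{2(p+1)}\Big)(u,u^p).
\end{equation}

Now let $u$ and $v$ be positive least-energy solutions. By \eqref{eq:level} we have $(u,u^p)=(v,v^p)$, so by \eqref{eq:pohozaev} the positive numbers $(h,u^p)$ and $(h,v^p)$ are equal. By \eqref{eq:normal}, the radial function $w:=u-v$ satisfies $\partial^s_nw=0$. It solves $(-\Delta)^sw=Ww$ in $B$, where
\[
W:=p\int_0^1\big(\theta u+(1-\theta)v\big)^{p-1}d\theta
\]
is continuous, positive, radial and nonincreasing in $B$. Proposition \ref{prop:hopf} gives $u=v$.
\end{proof}

\section{Final remarks and open questions}\label{sec:final}

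Proposition \ref{prop:nondeg} makes no assumption on the energy or on the Morse index. Continuation in $p$, which Theorem \ref{thm:main} did not need, therefore yields a stronger statement. We use \cite[Theorem 1.6]{DIS}: there is $p_0>1$ such that \eqref{eq:main} has exactly one positive solution for $1<p<p_0$.

\begin{cor}\label{cor:all}
Under the assumptions of Theorem \ref{thm:main}, problem \eqref{eq:main} has exactly one positive solution in $H^s_0(B)$.
\end{cor}

\begin{proof}
We first derive a priori bounds from the Pohozaev identity, in the manner of \cite{FLN}. Let $p$ vary in a small neighbourhood of a fixed exponent in $\left(1,\frac{N+2s}{N-2s}\right)$. The bounds below are uniform in $p$ and in the positive solution $u$. From \eqref{eq:K} at $t=\frac12$ and the monotonicity of $u$,
\[
u(\tfrac12)\ge\frac c2\int_0^{1/2}u^p\,t^\beta dt\ge C^{-1}u(\tfrac12)^p .
\]
Hence $u(\frac12)$ and $\int_0^{1/2}u^pt^\beta dt$ are bounded, and so is $(h,u^p)$. By \eqref{eq:pohozaev}, whose coefficient is positive for subcritical $p$, the integral $\int_Bu^{p+1}$ is bounded. Fix $r$ such that
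\[
\max\Big\{\frac N{2s},\frac{p+1}p\Big\}<r<\frac{p+1}{p-1}
\]
on the closure of the neighbourhood. Since $G(x,y)\le C|x-y|^{2s-N}$, H\"older's inequality gives
\[
\|u\|_\infty\le C\|u^p\|_{L^r(B)}\le C\|u\|_\infty^{\,p-\frac{p+1}r}.
\]
The last exponent is less than $1$, so $\|u\|_\infty\le C$. Also $\|u\|_\infty\le C\|u\|_\infty^p$, so $\|u\|_\infty\ge C^{-1}$.

The positive solutions are the nontrivial zeros in $C(\overline B)$ of $F(u,p):=u-G((u^+)^p)$, and both $F$ and $D_uF$ are continuous. The operator $G$ maps $L^\infty(B)$ boundedly into $C^s(\R^N)$ by \cite[Proposition 1.1]{RS1}, so it is compact on $C(\overline B)$. By the bounds above, the nontrivial zeros $(u,p)$ with $p$ in a compact subinterval form a compact set. At each of them $D_uF$ is invertible, by Proposition \ref{prop:nondeg} and the Fredholm alternative. The Implicit Function Theorem now shows that the number of positive solutions is finite and locally constant in $p$. It equals one for $p<p_0$, and hence for every subcritical $p$.
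\end{proof}

Our argument leaves two of the questions in \cite{DP} unanswered. The first concerns the equation $(-\Delta)^su=\lambda u+u^p$, with $\lambda$ positive and below the first eigenvalue. Proposition \ref{prop:hopf} still applies to its linearization, but \eqref{eq:dilation} acquires an additional term, and our proof that $\partial_n^sw=0$ breaks down. For $\lambda<0$, least-energy solutions are treated in \cite{FW2}. The second concerns convex domains other than the ball, where the factorization of Lemma \ref{lem:green} is not available.

\begin{thebibliography}{99}

\bibitem{Bucur} C. Bucur, \emph{Some observations on the Green function for the ball in the fractional Laplace framework}, Commun. Pure Appl. Anal. \textbf{15} (2016), 657--699.

\bibitem{FLN} D. G. de Figueiredo, P.-L. Lions, R. D. Nussbaum, \emph{A priori estimates and existence of positive solutions of semilinear elliptic equations}, J. Math. Pures Appl. \textbf{61} (1982), 41--63.

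\bibitem{DP} A. DelaTorre, E. Parini, \emph{Uniqueness of least-energy solutions to the fractional Lane-Emden equation in the ball}, arXiv:2310.02228.

\bibitem{DMIS} F. De Marchis, I. Ianni, A. Salda\~na, \emph{Asymptotic analysis and uniqueness of positive solutions to slightly subcritical fractional problems in symmetric domains}, arXiv:2611.28503.

\bibitem{DIS} A. Dieb, I. Ianni, A. Salda\~na, \emph{Uniqueness and nondegeneracy for Dirichlet fractional problems in bounded domains via asymptotic methods}, Nonlinear Anal. \textbf{236} (2023); arXiv:2207.11199.

\bibitem{DIS2} A. Dieb, I. Ianni, A. Salda\~na, \emph{Uniqueness and nondegeneracy of least-energy solutions to fractional Dirichlet problems}, arXiv:2310.01214.

\bibitem{DS} S. M. Djitte, F. Sueur, \emph{A few representation formulas for solutions of fractional Laplace equations}, arXiv:2309.09114.

\bibitem{FW1} M. M. Fall, T. Weth, \emph{Nondegeneracy properties and uniqueness of positive solutions to a class of fractional semilinear equations}, arXiv:2310.10577.

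\bibitem{FW2} M. M. Fall, T. Weth, \emph{Second radial eigenfunctions to a fractional Dirichlet problem and uniqueness for a semilinear equation}, arXiv:2405.02120.

\bibitem{FLS} R. L. Frank, E. Lenzmann, L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. \textbf{69} (2016), 1671--1726.

\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, \emph{Symmetry and related properties via the maximum principle}, Comm. Math. Phys. \textbf{68} (1979), 209--243.

\bibitem{JW} S. Jarohs, T. Weth, \emph{Symmetry via antisymmetric maximum principles in nonlocal problems of variable order}, Ann. Mat. Pura Appl. \textbf{195} (2016), 273--291.

\bibitem{JZZ} Y. Jiang, X. Zeng, H.-S. Zhou, \emph{Uniqueness and nondegeneracy of positive solutions for a class of fractional Schr\"odinger equations in $\R$}, arXiv:2611.20376.

\bibitem{Levin} J. J. Levin, \emph{A nonlinear Volterra equation not of convolution type}, J. Differential Equations \textbf{4} (1968), 176--186.

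\bibitem{Lin} C.-S. Lin, \emph{Uniqueness of least energy solutions to a semilinear elliptic equation in $\R^2$}, Manuscripta Math. \textbf{84} (1994), 13--19.

\bibitem{RS1} X. Ros-Oton, J. Serra, \emph{The Dirichlet problem for the fractional Laplacian: regularity up to the boundary}, J. Math. Pures Appl. \textbf{101} (2014), 275--302.

\bibitem{RS2} X. Ros-Oton, J. Serra, \emph{The Pohozaev identity for the fractional Laplacian}, Arch. Ration. Mech. Anal. \textbf{213} (2014), 587--628.

\bibitem{Rubin} B. Rubin, \emph{Fractional Integrals and Potentials}, Longman, Harlow, 1996.

\end{thebibliography}

\end{document}
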